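\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mcF}{\mathcal F}
\newcommand{\hil}{\mathcal H}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcC}{\mathcal C}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\one}{\mathbf 1}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Electrons in the massless Nelson model\\ are slower than light at all energies}
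\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider any number of non-relativistic electrons in the massless Nelson model, without infrared cut-off and at any non-zero coupling. We show that below any given energy their velocities obey a bound which is strictly smaller than the velocity of light. Consequently, asymptotic photon fields exist on the whole Hilbert space. For one electron we also show that the photon field of every state of bounded energy splits, at large times, into free radiation and a cloud attached to the electron. The proof represents the dynamics by random world lines which are sources of a classical wave field.
\end{abstract}

\section{Introduction}

Scattering theory of electrons and massless bosons (`photons') relies on the fact that radiation runs away from its sources. For non-relativistic electrons this is not guaranteed by kinematics, and it has been enforced by keeping the energy low. In the massless Nelson model the infraparticle states of Pizzo \cite{Pi05} and of Beaud, Dybalski and Graf \cite{BDG21}, which go back to ideas of Fr\"ohlich \cite{Fr73}, are constructed for small momenta and weak coupling. The same applies to the atom-electron scattering states of \cite{DP19}. The dressed ground states of \cite{HHS23} exist at any coupling, but for the non-relativistic electron only momenta $|P|<1$ are covered. Asymptotic completeness of Compton scattering is shown in \cite{FGS04} for slow electrons, at weak coupling and with an infrared cut-off. Even the construction of asymptotic photon fields in \cite{FGS01,GZ09} starts from states whose energy does not suffice to bring an electron to the velocity of light.

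At higher energies one expects that a fast electron is slowed down by Cherenkov radiation. Spectral evidence at weak coupling was given by De Roeck, Fr\"ohlich and Pizzo \cite{DFP10}. Related results concern a kinetic limit \cite{Er02}, massive bosons \cite{DS22} and a classical model \cite{FG14}. However, Cherenkov radiation stops at the velocity of light. Thus it leaves room for an electron which approaches this velocity and never separates from its radiation. We show that this does not happen: at every energy the electrons are slower than light by a definite amount.

The Hilbert space of $N$ electrons is $\hil=L^2(\R^{3N}_x;\mcF)$, where $\mcF$ is the symmetric Fock space over $L^2(\R^3_k)$ with vacuum $\Omega$. (Statistics of the electrons plays no role.) We write $x=(x_1,\dots,x_N)$, $p=-i\nabla_x$, $\Hf=\mathrm d\Gamma(|k|)$ and $\phi(f)=a(f)+a^*(f)$. The Hamiltonian is
\begin{equation}
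H=\frac{p^2}{2}+U(x)+\Hf+\sum_{i=1}^N\phi(v_{x_i}),\qquad v_{x_i}(k)=v(k)e^{-ik\cdot x_i},\quad v(k)=\lambda\frac{\chi(k)}{\sqrt{2|k|}} .
\end{equation}
Here $\lambda\in\R$, and the ultraviolet cut-off $\chi\in C_0^\infty(\R^3)$ is real, rotation invariant and equal to one near zero. The real potential $U$ is infinitesimally operator bounded w.r.t.\ $p^2$, so Coulomb forces among the electrons and static nuclei are allowed. The operator $H$ is self-adjoint on $D(p^2+\Hf)$ and bounded below. The velocity of light equals one. For $N=1$, $U=0$ this is the model of \cite{BDG21}. We write $\psi_t:=e^{-itH}\psi$.

\begin{theorem}\label{main}
Let $\lambda\neq0$ and $\Sigma\in\R$. There is $c_\Sigma<1$ with the following property. For every $\zeta\in C_0^\infty((-\infty,\Sigma))$ and $n\in\mathbb N$ there is a constant $C$ such that
\begin{equation}\label{speed}
\big\|\one(e\cdot x_i\geq a+c_\Sigma|t|+d)\,e^{-itH}\zeta(H)\,\one(e\cdot x_i\leq a)\big\|\leq Cd^{-n}
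\end{equation}
for all $i$, all unit vectors $e\in\R^3$, all $a,t\in\R$ and all $d\geq1$.
\end{theorem}

For $\lambda=0$, $U=0$ and $\Sigma\geq1/2$ the statement is false, so it cannot be reached by perturbing the free dynamics.

To state the consequences for scattering, let $L^2_\omega$ be the space of $f$ with $\|f\|_\omega:=\|(1+|k|^{-1/2})f\|_2<\infty$. For $\psi\in D(\Hf^{1/2})$ we denote by $a\psi$ the function $k\mapsto a(k)\psi$, which belongs to $L^2(\R^3,|k|d^3k;\hil)$. The photon position is $y=i\nabla_k$. Thus $\|\one(|y-x|\geq R)\,\eta(|k|)\,a\psi\|^2$ is the mean number of photons with frequencies selected by $\eta$ at distance at least $R$ from a single electron.

\begin{theorem}\label{scattering}
Let $\lambda\neq0$.
\begin{enumerate}
\item[(a)] For $f\in L^2_\omega$ and $f_t:=e^{-it|k|}f$ the limits
\[
W_+(f)\psi:=\lim_{t\to\infty}e^{itH}e^{i\phi(f_t)}\psi_t,\qquad a_+^{(*)}(f)\psi:=\lim_{t\to\infty}e^{itH}a^{(*)}(f_t)\psi_t
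\]
exist for all $\psi\in\hil$ and all $\psi\in D(|H|^{1/2})$, respectively. Moreover, $a_+(f)\psi=\int d^3k\,\overline{f(k)}\,(a_+\psi)(k)$ for some $a_+\psi\in L^2(\R^3,|k|d^3k;\hil)$.
\item[(b)] Let $N=1$ and $\psi\in\Ran\one(H\leq\Sigma)$. Define the cloud $\mcC_t$ by
\begin{equation}\label{splitting}
a\psi_t=e^{-it(H+|k|)}a_+\psi+\mcC_t .
\end{equation}
Then, for $\eta\in C_0^\infty((0,\infty))$, $n\in\mathbb N$, $0<\kappa\leq1$ and $R\geq0$,
\begin{equation}\label{cloud}
\limsup_{t\to\infty}\big\|\one(|y-x|\geq R)\,\eta(|k|/\kappa)\,\mcC_t\big\|_{L^2(\R^3;\hil)}\leq\frac{C}{(1+\kappa R)^{n}}\|\psi\|,
\end{equation}
where $C$ does not depend on $\kappa$, $R$, $\psi$.
\end{enumerate}
The same holds for $t\to-\infty$.
\end{theorem}

Part (b) is a completeness property, valid at all energies and couplings. Whatever is not accounted for by the asymptotic field has the shape of a Bloch--Nordsieck cloud: it contains a bounded number of photons per octave, and they stay within about a wavelength of the electron. We do not determine the infrared sector of the asymptotic field, so we do not prove that the infraparticle scattering states span $\hil$.

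Let us explain the proof of Theorem~\ref{main}. After adding some Gaussian noise, the electron positions and all soft field variables have a joint distribution, as in the construction of Husimi \cite{Hu40}. This distribution satisfies a continuity equation. In the spirit of Bohm \cite{Bo52} we obtain from it random world lines of the electrons. Since the coupling is linear, the field variables follow the classical wave equation with these world lines as sources. Energy conservation then says that the classical radiation of the world lines is no larger than vacuum noise plus a wave of controlled energy.

The rest is geometry. A retarded field cannot reach beyond a null plane which the sources have not yet crossed, while the advanced field has a fixed sign there. Hence an electron which pushes ahead of a null plane produces radiation that no other part of the world lines can cancel. Summed over many length scales, it exceeds the noise. Finally, an electron which merely keeps up with a null plane builds up a field of too large energy.

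Section~\ref{prelim} collects the tools. Theorem~\ref{main} is proven in Section~\ref{lines} and Theorem~\ref{scattering} in Section~\ref{clouds}. In the Conclusions we comment on the mass shell and on what remains open. The proofs of three auxiliary lemmas are given in the Appendices.

\section{Preliminaries}\label{prelim}

We use the standard energy bounds (cf.\ \cite[Lemma A.1]{BDG21}, \cite{FGS01})
\begin{equation}\label{energy}
\begin{gathered}
\|a(f)\psi\|\leq\||k|^{-1/2}f\|_2\|\Hf^{1/2}\psi\|,\qquad \|\phi(f)^n(1+\Hf)^{-n/2}\|\leq C_n\|f\|_\omega^n,\\
\|\Hf^n(H+i)^{-n}\|<\infty .
\end{gathered}
\end{equation}
The last one follows by induction, since the iterated commutators of $\Hf$ with $H$ are field operators, hence $H$-bounded.

The world lines will be provided by the superposition principle. Below $\R^\infty$ carries the product topology. A cylindrical function is a bounded $C^1$ function of finitely many coordinates with bounded gradient.

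\begin{lemma}\emph{\cite[Theorem 7.1]{AT14}}\label{superposition}
Let $\nu_t$, $t\in[0,T]$, be a weakly continuous family of probability measures on $\R^\infty$. Let $b^\alpha$ be Borel functions on $[0,T]\times\R^\infty$ with $\int_0^T\!\int|b^\alpha_t|\,d\nu_t\,dt<\infty$ for each $\alpha$. Suppose that $\partial_t\int G\,d\nu_t=\sum_\alpha\int b_t^\alpha\,\partial_\alpha G\,d\nu_t$ in the sense of distributions for all cylindrical $G$. Then there is a random continuous curve $\gamma$ in $\R^\infty$ such that $\gamma(t)$ has law $\nu_t$ and, almost surely, each coordinate is absolutely continuous with $\dot\gamma^\alpha(t)=b^\alpha_t(\gamma(t))$ a.e.
\end{lemma}

For a real function $g\in C_0^\infty(\R^4)$ we set
\[
\hat g(k):=\int dt\,d^3x\,e^{i|k|t-ik\cdot x}g(t,x),\qquad f_g(k):=\frac{\hat g(k)}{\lambda(2\pi)^3\sqrt{2|k|}},\qquad F_g:=\Delta*g,
\]
where $\Delta(t,x)=\operatorname{sgn}(t)\,\delta(|t|-|x|)/(4\pi|x|)$ is the propagator of the wave equation. Its Fourier representation gives
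\begin{equation}\label{F-formula}
F_g(t,x)=-2\Im\int d^3k\,\frac{\lambda}{\sqrt{2|k|}}\,e^{-i|k|t+ik\cdot x}f_g(k).
\end{equation}
For $\ell>0$ and $X=(t_X,x_X)\in\R^4$ let $g_{\ell,X}(Y):=\ell^{-3}g((Y-X)/\ell)$. This operation preserves $\|f_g\|_2$, and $F_{g_{\ell,X}}(Y)=\ell^{-1}F_g((Y-X)/\ell)$. Test functions with different scales or distant centres are almost orthogonal:

\begin{lemma}\label{overlap}
Let $\tn{g}:=\sum_{|\alpha|\leq3}\int d^4Y\,(1+|Y|)^2|\partial^\alpha g(Y)|$. Then, for $\ell\leq\ell'$,
\[
|\lan f_{g_{\ell,X}},f_{g'_{\ell',X'}}\ran|\leq C\,\frac{\ell}{\ell'}\,\frac{\tn{g}\,\tn{g'}}{1+|t_X-t_{X'}|/\ell'},\qquad |f_{g_{\ell,X}}(k)|\leq C\tn{g}\,\ell\,|k|^{-1/2}.
\]
\end{lemma}

Given a unit vector $e$, we use the null coordinates $z:=e\cdot x-t$, $\tilde z:=e\cdot x+t$ and the component $x_\perp$ orthogonal to $e$. For $\rho\geq1$ we define the boxes
\[
\mcB(\ell,\rho):=\{\,|z|\leq\ell,\ |\tilde z|\leq\rho\ell,\ |x_\perp|\leq\sqrt\rho\,\ell\,\}\subset\R^4 .
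\]
All our test functions will be assembled from the following ones.

\begin{lemma}\label{bump}
There are $c_0>0$ and real functions $g^{e,\rho}\in C_0^\infty(\R^4)$, $\rho\geq1$, with $\tn{g^{e,\rho}}\leq C\rho^C$, such that $g:=g^{e,\rho}_{\ell,0}$ has the following properties, uniformly in $e,\rho,\ell$:
\begin{enumerate}
\item[(a)] $g$ is supported in $|Y|\leq C\rho\ell$, and $F_g\geq0$ outside of the wedge $\{z>10\ell,\ \tilde z<0\}$.
\item[(b)] $F_g\geq c_0/(\sqrt\rho\,\ell)$ on $\mcB(9\ell,\rho)$.
\item[(c)] $\|f_g\|_2=1$ and $\||k|^{-1/2}f_g\|_2^2\leq C\rho^{1/4}\ell$.
\item[(d)] $\int_{|k|\geq R}d^3k\,|k|^{-1/2}|f_g(k)|\leq C_n\ell^{-1}(1+R\ell)^{-n}$ for all $R\geq0$, $n\in\mathbb N$.
\end{enumerate}
\end{lemma}

The last lemma reduces Theorem~\ref{main} to a bound on the mean displacement over one fixed time interval.

\begin{lemma}\label{reduction}
Suppose that there is $T\geq4$ such that
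\begin{equation}\label{mean}
\int_0^Tdt\,\lan\psi_t,e\cdot p_i\,\psi_t\ran\leq T-4
\end{equation}
for all $i$, all unit vectors $e$ and all unit vectors $\psi\in\Ran\one(H\leq\Sigma)$. Then (\ref{speed}) holds with $c_\Sigma=1-2/T$.
\end{lemma}

Lemmas~\ref{overlap} and \ref{bump} are proven in Appendix~\ref{app-test}, and Lemma~\ref{reduction} in Appendix~\ref{app-reduction}.

\medskip\noindent\textbf{Notation.} We write $\lan\xi\ran=(1+|\xi|^2)^{1/2}$. Positive constants $C,c$ may depend on $H$, $\Sigma$ and on parameters which have been fixed before. In Section~\ref{lines} they are independent of $T$, $\psi$, $e$ and of the world lines. There $T$ is an integer, and all statements are meant for sufficiently large $T$, with a threshold independent of $\psi$, $e$ and of the world lines.

\section{Electron world lines}\label{lines}

In this section we establish (\ref{mean}). All length scales will be powers of
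\begin{equation}\label{r}
r:=T^\varepsilon,\qquad \varepsilon^{-1}:=144(N+6)4^N .
\end{equation}
We call a real function $g\in C_0^\infty(\R^4)$ a \emph{profile} if
\begin{equation}\label{profile}
\int d^3k\,|k|^{-1/2}|f_g|\leq1,\qquad\int_{|k|\geq1/r}d^3k\,|k|^{-1/2}|f_g|\leq\frac1T .
\end{equation}
A path $q=(q_1,\dots,q_N):[0,T]\to\R^{3N}$ has $N$ world lines $t\mapsto(t,q_i(t))$. We measure their radiation during an interval $I\subset[0,T]$ by
\begin{equation}
R_I(g):=\sum_{i=1}^N\int_Idt\,\min\big\{F_g(X)\,:\,|X-(t,q_i(t))|\leq r\big\}.
\end{equation}
This expression is superadditive and positively homogeneous in $g$.

Let $\mcP$ be a set of profiles and $K\geq1$. We say that $q$ is \emph{admissible} if it is $K$-Lipschitz and the following holds. Let $g_1,\dots,g_m$, $m\geq1$, be translates of elements of $\mcP$ by vectors $X_1,\dots,X_m\in\Z^4$, each within distance one from a world line. Then, for every interval $I\subset[0,T]$,
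\begin{equation}\label{admissible}
\sum_{\mu=1}^mR_I(g_\mu)\leq K\Big(m+\sqrt{m\log T}\,\|f\|_2+r\,\||k|^{-1/2}f\|_2\Big),\qquad f:=\sum_{\mu=1}^mf_{g_\mu}.
\end{equation}
The second term on the r.h.s.\ accounts for the vacuum noise and the third for the energy of the state.

\begin{proposition}\label{paths}
There is $K\geq1$ with the following property. For every set $\mcP$ of at most $T^4$ profiles and every unit vector $\psi\in\Ran\one(H\leq\Sigma)$ there is a random $K$-Lipschitz path $q$ which is admissible with probability at least $1-T^{-2}$ and satisfies
\begin{equation}\label{expectation}
\Big|\,\mathbb E\big(q(T)-q(0)\big)-\int_0^Tdt\,\lan\psi_t,p\psi_t\ran\Big|\leq K .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Commuting observables.} Let $\one_<$ be the characteristic function of the ball $|k|\leq1/r$, on which $\chi=1$. We put
\[
\Hf^<:=\mathrm d\Gamma(\one_<|k|),\qquad h_{t,x}:=\one_<e^{i|k|t}\sum_iv_{x_i},\qquad H^>:=H-\Hf^<-\phi(h_{0,x}).
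\]
The operator $H^>$ acts trivially on the soft factor of the Fock space, and $H^>\geq p^2/4-C$. We add two copies of $\mcF$, whose operators carry the indices $1,2$, and set
\[
\Psi_t:=\big(e^{it\Hf^<}\psi_t\big)\otimes\Omega\otimes\Omega,\qquad\text{so that}\qquad i\partial_t\Psi_t=\big(H^>+\phi(h_{t,x})\big)\Psi_t .
\]
For $f=\one_<f$ the field operators
\[
\Phi(f):=\phi(f)+\sqrt2\,\phi_1(\bar f)+\phi_2(f)
\]
commute with each other, because the three commutators are in the ratio $1:-2:1$. They also commute with $H^>$ and $x$.

Next we smear in space and time. Let $u(\theta)=c(\theta+i)^{-\beta}$ and $w(\xi)=c\lan\xi\ran^{-\beta}$ be normalized in $L^2(\R)$ and $L^2(\R^{3N})$. We fix the integer $\beta\geq2$, depending only on $N$, so large that the density $|u(\theta)|^2w(\xi)^2$ gives mass at most $T^{-5}$ to the set $|\theta|+|\xi|>r/2$. In $L^2(\R_\theta\times\R^{3N}_q;\hil\otimes\mcF\otimes\mcF)$ we consider
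\[
\Xi_t(\theta,q):=u(\theta)w(q-x)\Psi_{t+\theta},\qquad \Xi'_t(\theta,q):=u(\theta)w(q-x)\,p\Psi_{t+\theta}.
\]
Let $g_\alpha$, $\alpha\in\mcP\times\Z^4$, be the lattice translates of the profiles and $f_\alpha:=\one_<f_{g_\alpha}$. Then $Z:=(q,\{\Phi(f_\alpha)\}_\alpha)$ is a countable commuting family of self-adjoint operators, which commutes with $\theta$ and $x$. Let $\nu_t$ be its distribution in the state $\Xi_t$. It is weakly continuous in $t$.

\emph{Step 2: The continuity equation.} We set
\[
s_\alpha(t,x):=i[\phi(h_{t,x}),\Phi(f_\alpha)]=-2\Im\lan h_{t,x},f_\alpha\ran.
\]
By (\ref{F-formula}) and (\ref{profile}),
\begin{equation}\label{source}
|F_{g_\alpha}|\leq C,\qquad\Big|s_\alpha(t,x)-\sum_iF_{g_\alpha}(t,x_i)\Big|\leq\frac CT .
\end{equation}
We define $b_t$, $b^\alpha_t$, $\pi_t$ as Radon--Nikodym derivatives, jointly measurable in $t$, by requiring for all real bounded Borel functions $G$
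\begin{align*}
\int Gb_t\,d\nu_t&=\Re\lan\Xi_t,G(Z)\Xi'_t\ran,\qquad
\int Gb^\alpha_t\,d\nu_t=\lan\Xi_t,G(Z)s_\alpha(t+\theta,x)\Xi_t\ran,\\
\int G\pi_t\,d\nu_t&=\lan\Xi_t,G(Z)\one(|\theta|+|q-x|>r/2)\Xi_t\ran .
\end{align*}
The functions $b^\alpha_t$ are bounded. If $G$ is a characteristic function, the Cauchy--Schwarz inequality gives
\begin{equation}\label{b-bound}
\int G|b_t|^2d\nu_t\leq\|G(Z)\Xi'_t\|^2 .
\end{equation}
We claim that
\[
\partial_t\int G\,d\nu_t=\int\Big(b_t\cdot\nabla_qG+\sum_\alpha b_t^\alpha\partial_\alpha G\Big)d\nu_t
\]
for cylindrical $G$. By Fourier transformation and approximation it suffices to consider $G(Z)=e^{i\xi\cdot q}e^{i\Phi(f)}$, where $f$ is a finite real combination of the $f_\alpha$. Integrating over $q$ replaces $e^{i\xi\cdot q}$ with a multiple of $e^{i\xi\cdot x}$, with the same factor on both sides. Now the claim follows from the equation for $\Psi_t$ and from
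\[
i[H^>,e^{i\xi\cdot x}]=\frac{i\xi}{2}\cdot\big(pe^{i\xi\cdot x}+e^{i\xi\cdot x}p\big),\qquad i[\phi(h_{t,x}),e^{i\Phi(f)}]=-2i\Im\lan h_{t,x},f\ran e^{i\Phi(f)} .
\]
Thus Lemma~\ref{superposition} yields a random curve $(\tilde q(t),\{\Phi_\alpha(t)\}_\alpha)$ with laws $\nu_t$ and velocity $(b_t,\{b_t^\alpha\}_\alpha)$. We have
\[
\mathbb E\big(\tilde q(T)-\tilde q(0)\big)=\int d\theta\,|u(\theta)|^2\int_0^Tdt\,\lan\psi_{t+\theta},p\psi_{t+\theta}\ran .
\]
As $\|p\psi_t\|\leq C$, this gives (\ref{expectation}) for $\tilde q$, with $C$ in place of $K$.

\emph{Step 3: The velocity.} We show that for every characteristic function $G$ and every $n$
\begin{equation}\label{velocity}
\|G\Xi'_t\|^2\leq C\|G\Xi_t\|^2+C_nr^{-n},
\end{equation}
where $G$ stands for $G(Z)$ and $C$ is independent of $n$. Since $\Hf^<\geq0$ and $\psi\in\Ran\one(H\leq\Sigma)$, the function $\theta\mapsto e^{i\Sigma\theta}\Psi_{t+\theta}$ is bounded and analytic in the upper half-plane. Hence $\theta\mapsto e^{i\Sigma\theta}G\Xi_t(\theta,\cdot)$ belongs to the Hardy space, on which $-i\partial_\theta\geq0$. Therefore
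\begin{equation}\label{hardy}
\Re\lan G\Xi_t,i\partial_\theta G\Xi_t\ran\leq\Sigma\|G\Xi_t\|^2 .
\end{equation}
The l.h.s.\ is a sum of three terms, coming from $u'$, $H^>$ and $\phi(h)$, where $h:=h_{t+\theta,x}$. The first is at least $-\beta\|G\Xi_t\|^2$. As for the second, we fix $\theta,q$, put $\xi:=u(\theta)G\Psi_{t+\theta}$ and use that $G$ commutes with $H^>$ and $p$. By the IMS formula and $|\nabla w|\leq\beta w$,
\[
\Re\lan w\xi,wH^>\xi\ran=\lan w\xi,H^>w\xi\ran-\tfrac12\||\nabla w|\xi\|^2\geq\tfrac18\|w\,p\xi\|^2-C\|w\xi\|^2 .
\]
So the second term is at least $\frac18\|G\Xi'_t\|^2-C\|G\Xi_t\|^2$. To treat the third, we write
\[
\phi(h)+2^{-1/2}a_1(\bar h)-a_2(h)=\phi'+i\phi''
\]
with self-adjoint field operators $\phi',\phi''$. The commutator of the l.h.s.\ with $\Phi(f)$ equals $(\lan h,f\ran-\lan f,h\ran)+\lan f,h\ran-\lan h,f\ran=0$. Hence $\phi'$ and $\phi''$ commute with $G$. Since $a_1$ and $a_2$ annihilate $\Xi_t$ and $|\phi'|\leq1+(\phi')^{2n}$, we obtain
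\[
|\Re\lan\Xi_t,G\phi(h)\Xi_t\ran|=|\lan\Xi_t,G\phi'\Xi_t\ran|\leq\|G\Xi_t\|^2+\|(\phi')^n\Xi_t\|^2 .
\]
The last term is at most $C_nr^{-n}$, by (\ref{energy}) and $\|h\|_\omega\leq Cr^{-1/2}$. Now (\ref{velocity}) follows from (\ref{hardy}).

Let $K_0^2:=2C$, with $C$ from (\ref{velocity}), and choose $G=\one(|b_t|>K_0)$. Then (\ref{b-bound}) and (\ref{velocity}) give $\int G|b_t|^2d\nu_t\leq2C_nr^{-n}$. We define the $K_0$-Lipschitz path
\[
q(t):=\tilde q(0)+\int_0^tds\,\dot{\tilde q}(s)\one(|\dot{\tilde q}(s)|\leq K_0).
\]
It satisfies $\mathbb E\sup_t|q(t)-\tilde q(t)|\leq T^{-4}$, which proves (\ref{expectation}).

\emph{Step 4: The noise.} Let $\Psi=\psi'\otimes\Omega\otimes\Omega$ with $\psi'\in\Ran\one(\Hf\leq r^2)$. This range is invariant under $a(f)$, so normal ordering and (\ref{energy}) give
\[
\lan\Psi,e^{\Phi(f)}\Psi\ran=e^{2\|f\|_2^2}\|e^{a(f)}\psi'\|^2\leq\exp\big(2\|f\|_2^2+2r\||k|^{-1/2}f\|_2\big)\|\Psi\|^2 .
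\]
We apply this to real multiples of $f$. By the Chebyshev inequality, the spectral measure of $\Psi$ gives mass at most $2T^{-21m}\|\Psi\|^2$ to the event
\begin{equation}\label{noise}
|\Phi(f)|>13\sqrt{m\log T}\,\|f\|_2+2r\||k|^{-1/2}f\|_2 .
\end{equation}
Fix an integer $s\in[0,T]$. For given $q\in\R^{3N}$ there are at most $T^{13}$ indices $\alpha$ whose lattice point is within distance $T^2$ from one of the points $(s,q_i)$. Consider the event that (\ref{noise}) holds for some $m\geq1$ and some $f=f_{\alpha_1}+\dots+f_{\alpha_m}$ with such indices. We decompose $\Xi_s$ by $\one(\Hf\leq r^2)$ and its complement. For the first part we use a union bound at fixed $(\theta,q)$. The second part has norm at most $C_nr^{-n}$ by (\ref{energy}). Thus the event has $\nu_s$-measure at most $4\sum_{m\geq1}T^{-8m}+C_nr^{-n}\leq T^{-5}$.

\emph{Step 5: Admissibility.} With probability at least $1-T^{-2}$ none of the events of Step 4 occurs, $\sup_t|q(t)-\tilde q(t)|\leq1$, and the time integral of $\pi_t$ along the curve is at most one. By (\ref{source}) we have, almost everywhere,
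\[
b_t^\alpha\geq\sum_i\min\big\{F_{g_\alpha}(X):|X-(t,\tilde q_i(t))|\leq r/2\big\}-C\pi_t-C/T .
\]
Integrating, we obtain $R_{[s,t]}(g_\alpha)\leq\Phi_\alpha(t)-\Phi_\alpha(s)+C$ for all $\alpha$ and all integers $s\leq t$. Rounding the endpoints of an interval changes $R_I(g_\alpha)$ by at most $C$. We sum over $\alpha_1,\dots,\alpha_m$ and use that (\ref{noise}) fails at the times $s$ and $t$. Since $\one_<$ decreases both norms of $f$, this gives (\ref{admissible}) for a suitable $K\geq K_0$.
\end{proof}

From now on the discussion is deterministic, and $q$ is an admissible path. Let $\mcE$ be a $T^{-1}$-dense set of at most $CT^2$ unit vectors, which contains the vector $e$ from (\ref{mean}). Then
\begin{equation}\label{net}
|\xi|\leq\max_{e\in\mcE}e\cdot\xi+1\qquad\text{for }|\xi|\leq3KT .
\end{equation}
Once $e\in\mcE$ is chosen, we write $z_j(t):=e\cdot q_j(t)-t$. These functions are $2K$-Lipschitz.

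A non-empty set $S$ of electrons is \emph{isolated} on an interval $I$ if, throughout $I$, all other electrons keep a distance of at least $|I|\log T$ from those in $S$. Such sets are found by the pigeonhole principle. Given $i$, $s$ and $0<d_0<\dots<d_N$, one of the $N$ intervals $(d_{a-1},d_a]$ contains none of the distances $|q_j(s)-q_i(s)|$. For this $a$,
\begin{equation}\label{cluster}
S:=\{j:|q_j(s)-q_i(s)|\leq d_{a-1}\}\ \text{ is isolated on }[s,s+\tau]\ \text{ if }\ d_{a-1}\leq\tau\leq d_a/r .
\end{equation}
The next lemma expresses the absence of cancellations at the front of such a set.

\begin{lemma}\label{cell}
Let $S$ be isolated on $I$, $\ell\geq2r$, $\rho\ell\leq|I|$ and $X\in\R^4$. Suppose that
\begin{equation}\label{front}
z_j(t)\leq z(X)+9\ell\quad\text{for all }j\in S\text{ and all }t\in I\text{ with }t\leq t_X .
\end{equation}
Suppose also that the set of $t\in I$ at which some world line from $S$ is in $X+\mcB(8\ell,\rho)$ has measure at least $\tau>0$. Then $R_I(g^{e,\rho}_{\ell,X})\geq c_0\tau/(\sqrt\rho\,\ell)$.
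\end{lemma}

\begin{proof}
The support of the test function is within distance $C|I|$ from a point $(t,q_j(t))$ with $j\in S$, $t\in I$. Over $I$, the $r$-neighbourhoods of the world lines outside of $S$ are therefore spacelike to this support, and they do not contribute. In the wedge of Lemma~\ref{bump}(a), translated by $X$, we have $z>z(X)+10\ell$ and $t<t_X-5\ell$. By (\ref{front}), the $r$-neighbourhoods of the world lines from $S$ avoid this wedge over $I$. So all integrands in $R_I$ are non-negative, and Lemma~\ref{bump}(b) gives the claim.
\end{proof}

On a single length scale this signal may be weaker than the noise, so we add up many scales. Let $\mcG$ be a finite set of real test functions with $\|f_g\|_2\leq1$. We fix a number $D$ such that $D\geq\#\mcG+1\geq2$ and $D\geq\tn{g}^2$ for all $g\in\mcG$. For $r^2\leq\ell\leq T$ consider the $J:=\lfloor\log\ell/\log D\rfloor$ scales
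\begin{equation}\label{scales}
\ell,\ \ell D,\ \dots,\ \ell D^{J-1}\ \in[\ell,\ell^2].
\end{equation}
A \emph{$(\mcG,\ell)$-tower} centred at $X$ is a sum of functions $g_{\ell',X}$, $g\in\mcG$, with at most one term for each scale $\ell'$ from (\ref{scales}). There are at most $D^J\leq T$ towers with a given centre.

\begin{lemma}\label{towers}
There is a constant $C_*$, independent of $\mcG$ and $D$, for which the following holds if $T$ is large depending on $D$. Assume that $\mcP$ contains all $(\mcG,\ell)$-towers centred at zero. Let $m=\lceil\ell^8\rceil$ and let $g_1,\dots,g_m$ be towers centred at lattice points within distance one from the world lines, whose time coordinates differ pairwise by at least $\ell^3$. If $R_I(g_\mu)\geq AJ/2>0$ for all $\mu$, then $A^2\leq C_*\log D$.
\end{lemma}

\begin{proof}
We order the centres in time. Lemma~\ref{overlap} gives $\|f_{g_\mu}\|_2^2\leq J(1+C\sum_{l\geq1}D^{1-l})\leq CJ$ and $|\lan f_{g_\mu},f_{g_{\mu'}}\ran|\leq CDJ/(\ell|\mu-\mu'|)$. Thus $f=\sum_\mu f_{g_\mu}$ satisfies $\|f\|_2^2\leq CmJ$. The same lemma gives $|f(k)|\leq C\sqrt D\,m\ell^2|k|^{-1/2}$. Splitting the integral at $|k|=m^{-1/2}\ell^{-2}$, we obtain
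\[
\||k|^{-1/2}f\|_2^2\leq C(J+D)m^{3/2}\ell^2\leq C(J+D)m^2\ell^{-2}\leq m^2r^{-2}.
\]
Now (\ref{admissible}) yields $AJ\leq C\sqrt{J\log T}$. Since $J\geq\varepsilon\log T/\log D$, the claim follows.
\end{proof}

For each $e\in\mcE$ we will use two families $\mcG$. The first one detects straight pieces of world lines. For an integer $M\geq2$ it consists of the functions
\[
g^V:=\gamma^{-1}\sum_{l=1}^Mg^{e,1}\big(\,\cdot-l(1,V)\big),\qquad V\in M^{-1}\Z^3,\quad|V|\leq2K .
\]
By Lemma~\ref{overlap} we can take $\gamma^2=CM\log M$, and we can take $D=(CM)^C$. We fix $M$ so large that
\begin{equation}\label{choice-M}
A_0:=c_0M/(K\gamma)\quad\text{satisfies}\quad A_0^2>C_*\log D,
\end{equation}
and call this family $\mcG_0^e$. The second family is $\mcG_1^e:=\{g^{e,\rho_0}\}$, with $D=(C\rho_0)^C$. We fix $\rho_0\geq1$ so large that
\begin{equation}\label{choice-rho}
A_1:=c_0\sqrt{\rho_0}\quad\text{satisfies}\quad A_1^2>C_*\log D .
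\end{equation}
The relevant scales are
\[
\ell_0:=r^2,\qquad\tau_*:=\ell_0^{11+2N},\qquad\ell_1:=\ell_0\tau_*,\qquad L_a:=\ell_1^{12\cdot4^a}\quad(0\leq a\leq N).
\]
By (\ref{r}) we have $L_N=T^{1/3}$. We now specify $\mcP$. For all $e\in\mcE$ it contains the $(\mcG_0^e,\ell_0)$-towers and the $(\mcG_1^e,\ell_1)$-towers centred at zero, and the functions $g^{e,L^2}_{L,0}$ with $L\in\{L_0,\dots,L_N\}$. These are profiles by Lemma~\ref{bump}(d), and $\#\mcP\leq CT^3\leq T^4$.

First we show that the electrons are not much faster than light.

\begin{lemma}\label{fast}
For all $i$ and $0\leq t\leq t'\leq T$ we have $|q_i(t')-q_i(t)|\leq(1+\rho_0^{-1})(t'-t)+K\tau_*$.
\end{lemma}

\begin{proof}
If this fails, the displacement over some interval of length $\tau_*$ exceeds $(1+\rho_0^{-1})\tau_*$. By (\ref{net}) there is $e\in\mcE$ for which $z_i$ increases by at least $\tau_*/(2\rho_0)$ over this interval. Let $s$ be a point of the interval at which $z_i(t)-t/(4\rho_0)$ is minimal. By the Lipschitz bound its distance from the right endpoint is at least $c\tau_*$. Thus
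\[
z_i(s+\tau)-z_i(s)\geq\tau/(4\rho_0)\qquad\text{for }0\leq\tau\leq c\tau_* .
\]
We apply (\ref{cluster}) with $d_a=\ell_0^{11+2a}$ and $\tau=\ell_0d_{a-1}\in[\ell_0^{12},\tau_*/\ell_0]$. On $I=[s,s+\tau]$ we define the record
\begin{equation}\label{record}
z^*(t):=\max\{z_j(t'):j\in S,\ s\leq t'\leq t\}.
\end{equation}
It increases by at least $\tau/(4\rho_0)-d_{a-1}\geq c\tau$. It is $2K$-Lipschitz, and it is locally constant where it exceeds all $z_j$, $j\in S$. Hence there is $j\in S$ whose \emph{record times}, i.e.\ the $t\in I$ with $z_j(t)=z^*(t)$, have measure at least $c\tau$.

Next we use that a Lipschitz function is almost affine on most scales (cf.\ \cite{Do85}). Let $Y:=(q_j,z^*-z_j)$, extended by constants outside of $I$. We call a scale $\ell$ of the $(\mcG_0^e,\ell_0)$-towers \emph{straight at $t$} if
\begin{equation}\label{straight}
\frac1\ell\Big|Y(t+l\ell)-Y(t)-\frac lM\big(Y(t+M\ell)-Y(t)\big)\Big|\leq1\quad\text{for all integers }|l|\leq M .
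\end{equation}
As a function of $t$, the l.h.s.\ is the modulus of a Fourier multiplier applied to $\dot Y$. The symbol is bounded by $C\min(|\ell\xi|,|\ell\xi|^{-1})$, and these bounds are square summable over the scales, uniformly in $\xi$. By the Plancherel theorem, the integral over $t$ of the number of scales which are not straight at $t$ is at most $C\|\dot Y\|_2^2\leq C\tau$. So at least $J/2$ scales are straight at $t$, except on a set of measure $C\tau/J$. Since $J\to\infty$ as $T\to\infty$ and $\tau\geq\ell_0^{12}$, we can choose $\lceil\ell_0^8\rceil$ record times outside of this set, at distance at least $2\ell_0^3$ from each other and from the ends of $I$.

Let $t$ be one of them, $X$ a lattice point nearest to $(t,q_j(t))$, and $\ell$ a scale straight at $t$. We choose $V\in M^{-1}\Z^3$ within distance $1/M$ from $(q_j(t+M\ell)-q_j(t))/(M\ell)$ and put $X_l:=X+l\ell(1,V)$ for $1\leq l\leq M$. By (\ref{straight}),
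\[
|X_l-(t+l\ell,q_j(t+l\ell))|\leq2\ell+1 .
\]
Hence the world line spends at least the time $\ell/K$ within distance $5\ell$ from $X_l$, thus in $X_l+\mcB(8\ell,1)$. The function $z^*-z_j$ is non-negative and vanishes at $t$. Combining (\ref{straight}) for $l$ and $-l$, we see that it is at most $2\ell$ at $t+l\ell$. Therefore (\ref{front}) holds at $X_l$. Lemma~\ref{cell} gives $R_I(g^{e,1}_{\ell,X_l})\geq c_0/K$, and so $R_I(g^V_{\ell,X})\geq A_0$.

Summing over the straight scales, we obtain a tower $g$ centred at $X$ with $R_I(g)\geq A_0J/2$. By Lemma~\ref{towers} this contradicts (\ref{choice-M}).
\end{proof}

Lemma~\ref{fast} confines an electron at a record time to a long box, where the signal is stronger. This gives a much better bound.

\begin{lemma}\label{slow}
If $S$ is isolated on $I=[s,s']$, then for every $e\in\mcE$
\[
\max_{j\in S}z_j(s')\leq\max_{j\in S}z_j(s)+L_0 .
\]
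\end{lemma}

\begin{proof}
Otherwise the record (\ref{record}) increases by more than $L_0=\ell_1^{12}$ on $I$. So the record times of the electrons from $S$ have total measure at least $L_0/(2K)$. We choose $\lceil\ell_1^8\rceil$ of them, at distance at least $2\ell_1^3$ from each other and from the ends of $I$. Let $t$ be one of them, with $z_j(t)=z^*(t)$, and let $X$ be a lattice point nearest to $(t,q_j(t))$. Then (\ref{front}) holds for every $\ell\in[\ell_1,\ell_1^2]$.

For $0\leq\tau\leq\rho_0\ell$ let $\xi:=q_j(t)-q_j(t-\tau)$. The record property and Lemma~\ref{fast} give
\[
\tau\leq e\cdot\xi\leq|\xi|\leq\tau+2\ell,\qquad\text{hence}\qquad|\xi_\perp|^2\leq4\ell\tau+4\ell^2\leq8\rho_0\ell^2 .
\]
Thus the world line stays in $X+\mcB(8\ell,\rho_0)$ for the time $\rho_0\ell$, and $R_I(g^{e,\rho_0}_{\ell,X})\geq A_1$ by Lemma~\ref{cell}. Summing over all scales of the $(\mcG_1^e,\ell_1)$-towers and applying Lemma~\ref{towers}, we contradict (\ref{choice-rho}).
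\end{proof}

It remains to exclude motion at the velocity of light.

\begin{lemma}\label{luminal}
For all $e\in\mcE$ and all $i$ we have $e\cdot(q_i(T)-q_i(0))\leq T-\sqrt T$.
\end{lemma}

\begin{proof}
Let $0\leq s\leq T-T^{1/3}$. We apply (\ref{cluster}) with $d_a=L_a$, and put $L:=L_{a-1}$ and $\tau:=L^3\leq T^{1/3}$. The set $S$ is isolated on $I=[s,s+\tau]$ and on all its subintervals. We claim that
\begin{equation}\label{lag}
z_i(s+\tau)\leq z_i(s)-1 .
\end{equation}
Suppose otherwise, and place the origin at $(s,q_i(s))$. Let $t\in[0,\tau]$. Lemma~\ref{slow} on $[0,t]$, used for all directions in $\mcE$, and (\ref{net}) give
\[
z_j(t)\leq2L,\qquad|q_j(t)|\leq t+2L+1\qquad\text{for all }j\in S .
\]
Lemma~\ref{slow} on $[t,\tau]$ shows that $z_j(t)\geq-1-L_0\geq-2L$ for some $j\in S$. For this $j$
\[
|q_{j}(t)_\perp|^2=\big(|q_j(t)|-e\cdot q_j(t)\big)\big(|q_j(t)|+e\cdot q_j(t)\big)\leq2(4L+1)(\tau+2L+1)\leq9L^4 .
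\]
So at every time in $I$ some world line from $S$ is in $\mcB(3L,L^2)$. Let $X$ be a lattice point nearest to $(s,q_i(s))$. Lemma~\ref{cell}, inequality (\ref{admissible}) with $m=1$ and Lemma~\ref{bump}(c) give
\[
c_0L\leq R_I\big(g^{e,L^2}_{L,X}\big)\leq K\big(1+\sqrt{\log T}+CrL^{3/4}\big).
\]
This is impossible, since $L\geq r^{24}$. Thus (\ref{lag}) holds.

Starting from $s=0$, we iterate (\ref{lag}) until $s>T-T^{1/3}$. This takes at least $T^{2/3}-1$ steps. Hence $z_i(T)-z_i(0)\leq1-T^{2/3}+2KT^{1/3}\leq-\sqrt T$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{main}.} We apply Proposition~\ref{paths} with the set $\mcP$ specified above. For admissible paths we use Lemma~\ref{luminal}, and for the remaining ones the Lipschitz bound. This gives
\[
\int_0^Tdt\,\lan\psi_t,e\cdot p_i\psi_t\ran\leq T-\sqrt T+KT\cdot T^{-2}+K\leq T-4
\]
for a sufficiently large $T$, which is independent of $\psi$, $e$, $i$. The theorem now follows from Lemma~\ref{reduction}. \qed

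\section{Radiation and photon clouds}\label{clouds}

We will use Theorem~\ref{main} in the following form. Let $\zeta\in C_0^\infty(\R)$, choose $\Sigma'>\sup\supp\zeta$ and $c'\in(c_{\Sigma'},1)$. Note that $c_{\Sigma'}\geq1/2$ by construction. There are finitely many unit vectors $e$ such that $\max_e e\cdot\xi\geq(c_{\Sigma'}/c')|\xi|$ for all $\xi\in\R^3$. Hence, uniformly in $a\in\R^3$, $t\in\R$ and $d\geq1$,
\begin{equation}\label{ball}
\big\|\one(|x_i-a|\geq c'|t|+d)\,e^{-itH}\zeta(H)\,\one(|x_i-a|\leq d/4)\big\|\leq C_nd^{-n}.
\end{equation}

\noindent\textbf{Proof of Theorem~\ref{scattering}(a).} We follow the Cook argument of \cite{FGS01}. Let $f\in C_0^\infty(\R^3\setminus\{0\})$ and $\psi=\zeta(H)\psi'$, where $\psi'$ has compact support in $x$. The time derivatives of the approximating vectors are bounded in norm by $2\sum_i\|\lan f_t,v_{x_i}\ran\psi_t\|$. The function $\lan f_t,v_{x_i}\ran$ is bounded, and it is $O(t^{-n})$ for $|x_i|\leq(1+c')t/2$ by non-stationary phase. In the complementary region $\psi_t$ is $O(t^{-n})$ by (\ref{ball}). So the limits exist for such $f,\psi$, and in general by density and (\ref{energy}).

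The functions $\Theta(t):=e^{it(H+|k|)}a\psi_t$ are bounded in $L^2(\R^3,|k|d^3k;\hil)$, and $\int d^3k\,\bar f\,\Theta(t)=e^{itH}a(f_t)\psi_t$. Hence they converge weakly, and the limit is $a_+\psi$. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{scattering}(b).} Let $\|\psi\|=1$. The pull-through formula $aH=(H+|k|)a+v_x$ gives $\partial_t\Theta(t)=-ie^{it(H+|k|)}v_x\psi_t$. Thus the cloud has two representations,
\begin{equation}\label{two}
\mcC_t=i\int_0^\infty ds\,e^{is(H+|k|)}v_x\psi_{t+s}=e^{-it(H+|k|)}\mcC_0-i\int_{-t}^0ds\,e^{is(H+|k|)}v_x\psi_{t+s},
\end{equation}
where the first integral converges weakly. As in the Enss method \cite{En78}, we will use the first one for outgoing photons and the second one for incoming photons.

First we remove the high energies. We choose real $\zeta,\zeta_1\in C_0^\infty(\R)$ with $\zeta=1$ on $[\inf H,\Sigma]$ and $\zeta_1=1$ on $[\inf H,\sup\supp\zeta]$. Then $(1-\zeta_1(H))\zeta(H+|k|)=0$. From $a_+\psi_s=e^{-is(H+|k|)}a_+\psi$ we get $a_+\psi=\zeta(H+|k|)a_+\psi$, so $(1-\zeta_1(H))a_+\psi=0$. Let $\tilde\zeta$ be a compactly supported almost analytic extension of $\zeta$ and $H_k:=e^{ik\cdot x}He^{-ik\cdot x}=H-k\cdot p+k^2/2$. The pull-through formula, applied to $a\zeta(H)\psi_t$, gives
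\begin{align*}
(1-\zeta_1(H))\mcC_t(k)&=v(k)e^{-ik\cdot x}\,\Gamma(k)\psi_t,\\
\Gamma(k)&:=-(1-\zeta_1(H_k))\int\frac{d^2z}{\pi}\,\bar\partial\tilde\zeta(z)\,(H_k+|k|-z)^{-1}(H-z)^{-1}.
\end{align*}
On the support of $v$ we have $\|\partial_k^\alpha\Gamma(k)\|\leq C_\alpha|k|^{-|\alpha|}$. Since $e^{ik\cdot x}(y-x)e^{-ik\cdot x}=i\nabla_k$, it follows that
\[
\|\lan\kappa(y-x)\ran^n\eta(|k|/\kappa)(1-\zeta_1(H))\mcC_t\|\leq C_n\kappa .
\]

It remains to consider $\zeta_1(H)\mcC_t$. Let $c'$ be as in (\ref{ball}) for $\zeta_1$, and $\delta:=(1-c')/4$. By a finite partition of unity we may replace $\eta(|k|/\kappa)$ with $\eta_\kappa(k):=\eta_1(k/\kappa)$, where $\eta_1\in C_0^\infty(\R^3\setminus\{0\})$ is supported in a cone $|k/|k|-e|<\delta$. In the position representation the function $e^{is|k|}\eta_\kappa v_x$ is $G_s(y-x)$, where
\[
G_s(y):=(2\pi)^{-3/2}\int d^3k\,e^{ik\cdot y+is|k|}\eta_\kappa(k)v(k).
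\]
By scaling and non-stationary phase, $|G_s|\leq C\kappa^{5/2}$ and
\begin{equation}\label{nonstat}
|G_s(y)|\leq C_n\kappa^{5/2}\lan\kappa(y+se)\ran^{-n}\qquad\text{if }|y+se|\geq2\delta|s| .
\end{equation}
We divide the configuration space of the electron into cubes $Q$ of side $1/\kappa$ with centres $a_Q$, and define complementary projections
\[
P_\pm:=\sum_Q\one(x\in Q)\,\one\big(\pm e\cdot(y-a_Q)\geq0\big).
\]
Fix $y$, $Q$ and $s$ such that $\xi:=y-a_Q$ satisfies $s\,e\cdot\xi\geq0$. Then $|\xi+se|\geq\max(|s|,|\xi|)\geq(1-\delta)|s|+\delta|\xi|$. Put $d:=\delta(|s|+|\xi|)/2$. In the region $|x-a_Q|\leq c'|s|+d$ we have $|y-x+se|\geq2\delta|s|+d$, so (\ref{nonstat}) applies. On the shells $d'\leq|x-a_Q|-c'|s|\leq2d'$ with $d'\geq\max(d,4/\kappa)$ we use the adjoint of (\ref{ball}) and sum over dyadic $d'$. If $d<4/\kappa$, we use $|G_s|\leq C\kappa^{5/2}$ in the region in between. Altogether,
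\[
\big\|\one(x\in Q)\zeta_1(H)e^{isH}G_s(y-x)\lan\kappa(x-a_Q)\ran^2\big\|\leq C_n\kappa^{5/2}\lan\kappa(|s|+|\xi|)\ran^{-n}.
\]
We square, integrate over $y$ and sum over $Q$, using $\sum_Q\lan\kappa(x-a_Q)\ran^{-4}\leq C$. The result is
\[
\big\|\lan\kappa(y-x)\ran^nP_\pm\zeta_1(H)\eta_\kappa e^{is(H+|k|)}v_x\psi_{t+s}\big\|\leq C_n\kappa\lan\kappa s\ran^{-2}\qquad\text{for }\pm s\geq0 .
\]
Inserting this into (\ref{two}), we obtain, uniformly in $t\geq0$ and $\kappa$,
\[
\big\|\lan\kappa(y-x)\ran^n\big(\zeta_1(H)\eta_\kappa\mcC_t-P_-e^{-it(H+|k|)}\zeta_1(H)\eta_\kappa\mcC_0\big)\big\|\leq C_n .
\]
Finally, the term with $P_-$ tends to zero in norm as $t\to\infty$. Indeed, $\eta_\kappa\mcC_0$ can be approximated by finite sums of vectors $f\otimes\psi'$, where $f$ is smooth and compactly supported in the cone, and $\psi'$ has compact support in $x$. Up to errors which tend to zero, $e^{-it|k|}f$ is supported in $e\cdot y\geq(1-2\delta)t$, while $e^{-itH}\zeta_1(H)\psi'$ is supported in $|x|\leq(1-3\delta)t$ by (\ref{ball}). For large $t$ the projection $P_-$ vanishes there. This proves (\ref{cloud}). The case $t\to-\infty$ is symmetric. \qed

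\section{Conclusions}

We have shown that the interaction with the massless field keeps non-relativistic electrons strictly inside the light cone. The separation of matter from radiation, which scattering theory of this model has so far obtained from a low energy assumption, thus holds at every energy and every non-zero coupling.

The bound is also visible on the mass shell. Let $N=1$, $U=0$, and let $E_P$ be the infimum of the spectrum at total momentum $P$, which is a continuous function. Suppose that $E_P<\Sigma$, and take unit vectors $\psi$ whose energy-momentum support shrinks to $(E_P,P)$. They are almost stationary on $[0,T]$, so (\ref{mean}) gives $|\lan\psi,p\psi\ran|\leq c_\Sigma+o(1)$. With $e^{ik\cdot x}\psi$ as a trial vector we obtain $E_{P+k}\leq E_P+c_\Sigma|k|+k^2/2$. Hence $|\nabla E_P|<1$ wherever the gradient exists. The dressing function $v(k)/(|k|-k\cdot\nabla E_P)$, on which the construction of \cite{BDG21} is based, therefore has no Cherenkov singularity at any such momentum.

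Our proof gives no realistic value of $1-c_\Sigma$. It uses that the retarded propagator is positive and that all charges have the same sign, so it does not apply to the Pauli--Fierz model. The main remaining question is full asymptotic completeness. Given Theorem~\ref{scattering}, one still has to identify the infrared representation of $a_+$ and to show that the electron with its cloud ends up on a mass shell.

\appendix

\section{Proof of Lemmas~\ref{overlap} and \ref{bump}}\label{app-test}

\noindent\textbf{Proof of Lemma~\ref{overlap}.} We have $\widehat{g_{\ell,X}}(k)=\ell\hat g(\ell k)e^{i|k|t_X-ik\cdot x_X}$, which gives the second bound. For the first one we may assume by scaling that $\ell\leq\ell'=1$. Let $(\tau,\xi):=X'-X$. In spherical coordinates $k=\omega e_k$ the scalar product is a constant multiple of
\[
\ell\int d\Omega(e_k)\int_0^\infty d\omega\,h(\omega,e_k)\,e^{i\omega(\tau-e_k\cdot\xi)},\qquad h(\omega,e_k):=\omega\,\overline{\hat g(\ell\omega e_k)}\,\hat g'(\omega e_k).
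\]
Here $h(0,e_k)=0$ and $|\partial_\omega^jh|\leq C\tn{g}\,\tn{g'}\lan\omega\ran^{-2}$ for $j\leq2$. After two integrations by parts the inner integral is bounded by $C\tn{g}\,\tn{g'}\lan\tau-e_k\cdot\xi\ran^{-2}$. The angular integral of the last factor is at most $C\lan\tau\ran^{-2}$ if $|\xi|\leq|\tau|/2$, and at most $C\lan\xi\ran^{-1}$ in any case. \qed

\medskip
\noindent\textbf{Proof of Lemma~\ref{bump}.} By rotation and scaling it suffices to consider one vector $e$ and $\ell=1$. Let $e'$ be a unit vector orthogonal to $e$. The compact set $\mcB(9,1)-20(1,e')$ lies in the open wedge $\{z>10,\tilde z<0\}$. We choose $g^{e,1}\geq0$ supported in the wedge and strictly positive on this set.

The wedge contains the backward light cones of its points. Hence, outside of the wedge, only the positive, retarded part of $\Delta$ contributes to $F_{g^{e,1}}$. This contribution is strictly positive on $\mcB(9,1)$, because $(1,e')$ is lightlike. In particular $f_{g^{e,1}}\neq0$ by (\ref{F-formula}), and we normalize it to one. Now let
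\[
g^{e,\rho}(z,\tilde z,x_\perp):=\rho^{-3/2}g^{e,1}\big(z,\tilde z/\rho,x_\perp/\sqrt\rho\big).
\]
This change of variables is a Lorentz boost combined with a dilation by $\sqrt\rho$. Since $\Delta$ is boost invariant and homogeneous of degree $-2$, we obtain (a) and (b). The bound on $\tn{g^{e,\rho}}$ is clear.

Let $k_\pm:=|k|\pm e\cdot k$, and define $k'$ by $k'_+=k_+$, $k'_-=\rho k_-$, $k'_\perp=\sqrt\rho\,k_\perp$. Then
\[
\hat g^{e,\rho}(k)=\sqrt\rho\,\hat g^{e,1}(k'),\qquad\frac{d^3k'}{|k'|}=\rho\frac{d^3k}{|k|},\qquad\tfrac12\rho^{-1/4}(k'_+)^{3/4}(k'_-)^{1/4}\leq|k|\leq|k'| .
\]
The function $\hat g^{e,1}$ is bounded and rapidly decreasing, and $(k'_+)^{-3/4}(k'_-)^{-1/4}$ is integrable over the unit sphere. Changing variables to $k'$ gives (c) and (d). \qed

\section{Proof of Lemma~\ref{reduction}}\label{app-reduction}

We use a discrete-time variant of the monotonicity method for maximal velocity bounds, which goes back to Sigal and Soffer (see \cite{APSS21}). It suffices to consider $t\geq0$. For negative times one uses (\ref{mean}) with $-e$ and $\psi_{-T}$.

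Let $A:=\lfloor e\cdot x_i-a\rfloor$, and let $B$ be a $C_0^\infty$ function of $H$. By the Helffer--Sj\"ostrand formula all iterated commutators of $B$ with $e\cdot x_i$ are bounded. Hence, for all $l$,
\begin{equation}\label{blocks}
\|\one(A=m)B\one(A=m')\|\leq C_l\lan m-m'\ran^{-l},
\end{equation}
uniformly in $e$, $a$ and for functions from bounded subsets of $C_0^\infty(\R)$. Fix $n\geq1$ and put $w(\xi):=\lan\xi\ran^{-n}$, $W(\xi):=\int_{-\infty}^\xi w^2$. Then
\begin{align*}
|w(\xi)-w(\xi')|&\leq C|\xi-\xi'|\lan\xi-\xi'\ran^nw(\xi'),\\
|W(\xi)-W(\xi')-(\xi-\xi')w(\xi)w(\xi')|&\leq C|\xi-\xi'|^2\lan\xi-\xi'\ran^{2n}w(\xi)w(\xi').
\end{align*}
For $s\geq1$ and $b\in\R$ let $w_b:=w((A-b)/s)$ and $W_b:=W((A-b)/s)$. By (\ref{blocks}) and the Schur test we have, uniformly in $b$,
\begin{equation}\label{commutators}
[w_b,B]=O(s^{-1})w_b,\qquad[W_b,B]=w_b\big(s^{-1}[A,B]+O(s^{-2})\big)w_b,
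\end{equation}
where $[A,B]$ is bounded and the errors are meant in operator norm.

We choose $\zeta_0,\zeta_1\in C_0^\infty((-\infty,\Sigma);[0,1])$ with $\zeta_0=1$ on $\supp\zeta$ and $\zeta_1=1$ on $\supp\zeta_0$, and set $B:=e^{-iTH}\zeta_1(H)$. Let $\psi\in\Ran\zeta(H)$ and $\varphi:=\zeta_0(H)w_b\psi\in D(A)$. By (\ref{commutators}),
\begin{equation}\label{close}
\|w_b\psi-\varphi\|+\|w_b\psi_T-\varphi_T\|\leq Cs^{-1}\|w_b\psi\| .
\end{equation}
Since $0\leq e\cdot x_i-a-A\leq1$, the assumption (\ref{mean}) gives
\[
\lan\varphi_T,[A,B]\varphi\ran=\lan\varphi_T,A\varphi_T\ran-\lan\varphi,A\varphi\ran\leq(T-3)\|\varphi\|^2 .
\]
Using $B\psi=\psi_T$, $B^*\psi_T=\psi$, (\ref{commutators}) and (\ref{close}), we conclude that
\[
\lan\psi_T,W_b\psi_T\ran-\lan\psi,W_b\psi\ran=\lan\psi_T,[W_b,B]\psi\ran\leq\big(s^{-1}(T-3)+Cs^{-2}\big)\|w_b\psi\|^2 .
\]
On the other hand, $W_{b+T-2}\leq W_b-(s^{-1}(T-2)-Cs^{-2})w_b^2$, and $\|w_b\psi_T\|\geq(1-Cs^{-1})\|w_b\psi\|$ by (\ref{close}). Thus we can fix $s$ so large that
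\begin{equation}\label{monotone}
\lan\psi_T,W_{b+T-2}\,\psi_T\ran\leq\lan\psi,W_b\psi\ran\qquad\text{for all }b\in\R,\ \psi\in\Ran\zeta(H).
\end{equation}

Now let $t=lT+t'$ with $l\in\mathbb N_0$, $0\leq t'<T$, and $\psi:=e^{-it'H}\zeta(H)\one(e\cdot x_i\leq a)\psi'$ with $\|\psi'\|=1$. Treating $A\leq b/2$ and $A>b/2$ separately, we get from (\ref{blocks}) that $\lan\psi,W_b\psi\ran\leq Cb^{1-2n}$ for $b\geq1$. Iterating (\ref{monotone}) $l$ times, we obtain
\[
W(0)\,\big\|\one\big(A\geq b+l(T-2)\big)\psi_{lT}\big\|^2\leq Cb^{1-2n}.
\]
Since $l(T-2)\leq c_\Sigma t$ and $n$ is arbitrary, the choice $b=d-1$ gives (\ref{speed}) for $d\geq2$. For $d<2$ the bound is trivial. \qed

\end{document}
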